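\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rL}{\mathrm L}
\newcommand{\rC}{\mathrm C}
\newcommand{\rB}{\mathrm B}
\newcommand{\rd}{\mathrm d}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sH}{\mathscr H}
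\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sR}{\mathscr R}
\newcommand{\sV}{\mathscr V}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title[Von Neumann equivalence rigidity in rank one]{Von Neumann equivalence rigidity of quaternionic and octonionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be $\mathrm{PSp}(n,1)$ with $n\geq2$, or $\mathrm F_{4(-20)}$. We prove that a countable group is von Neumann equivalent to a lattice in $G$ if and only if it is itself a lattice in $G$ modulo a finite normal subgroup. The coupling may be any semifinite von Neumann algebra, and no integrability or ergodicity is assumed. The main step shows that every von Neumann self-coupling of a uniform lattice carries a unique equivariant spectral measure on $G$.
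\end{abstract}

\keywords{Measure equivalence; Noncommutative Poisson boundaries; Rank one lattices; Uniformly bounded representations; von Neumann equivalence}

\maketitle

\section{Introduction and statement of the main results}

Let $\Gamma$ and $\Lambda$ be countable groups. A {\em fundamental domain} for an action on a von Neumann algebra is a projection whose translates sum to $1$. Following Ishan--Peterson--Ruth \cite{IPR19}, a {\em coupling} of $\Gamma$ and $\Lambda$ is a von Neumann algebra $\sM$ with a faithful normal semifinite trace $\Tr$ and a trace preserving action of $\Gamma\times\Lambda$, such that each of the two groups has a fundamental domain of finite trace. The groups are {\em von Neumann equivalent} if a coupling exists. Abelian couplings give Gromov's measure equivalence. At the other extreme, an isomorphism $\rL(\Gamma)\cong\rL(\Lambda)$ makes $\rB(\ell^2(\Lambda))$ into a coupling.

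Throughout, $X$ is the quaternionic hyperbolic space of dimension $n\geq2$ or the octonionic hyperbolic plane, and $G=\operatorname{Isom}(X)$. Thus $G$ is $\mathrm{PSp}(n,1)$ or $\mathrm F_{4(-20)}$. These are the centre-free simple Lie groups of real rank one with property (T). Our main result determines the von Neumann equivalence class of their lattices.

\begin{letterthm}\label{thm-main}
Let $\Gamma<G$ be a lattice. A countable group $\Lambda$ is von Neumann equivalent to $\Gamma$ if and only if there is a homomorphism $\rho:\Lambda\to G$ whose kernel is finite and whose image is a lattice.

Suppose moreover that $\Gamma$ is uniform and that $\sM$ is a coupling, with fundamental domains $p$ for $\Gamma$ and $r$ for $\Lambda$. Then one can choose $\rho$ together with an $\sM$-valued spectral measure $E_0$ on $G$ so that
$$(\gamma,\lambda)\cdot E_0(U)=E_0(\gamma U\rho(\lambda)^{-1})\quad\text{and}\quad\frac{\Tr(p)}{\Tr(r)}=|\ker\rho|\,\frac{\vol(G/\Gamma)}{\vol(G/\rho(\Lambda))}.$$
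\end{letterthm}

The model for this statement is Furman's measure equivalence rigidity theorem for higher rank lattices \cite{Fu99}. In rank one, Bader--Furman--Sauer \cite{BFS13} treated integrable abelian couplings of real hyperbolic lattices. For our groups $G$, the cocycle superrigidity theorems of \cite{CZ94,FH06} require square integrability. For general couplings, Ishan \cite{Is21} showed that the Cowling--Haagerup constant is an invariant (see also \cite{Ba22}), which recovers $n$ within the family $\mathrm{PSp}(n,1)$.

The closest earlier work is \cite{OAI26}. It classifies the bifinite correspondences between the factor of a property (T) lattice, including those in $G$, and any other icc group factor, and so leads to $\mathrm W^*$-superrigidity. Such correspondences give couplings that are type $\mathrm I$ factors, and the rank one argument there uses a spectral gap for finite modules. Theorem \ref{thm-main} concerns all couplings. In particular it includes the abelian ones, with no integrability hypothesis.

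\begin{lettercor}\label{cor-main}
Let $\Gamma<G$ be a lattice and $\Lambda$ a countable group. The following are equivalent:
\begin{itemize}
\item[$(\rm i)$] $\Gamma$ and $\Lambda$ are measure equivalent.
\item[$(\rm ii)$] $\Gamma$ and $\Lambda$ are von Neumann equivalent.
\item[$(\rm iii)$] $\rL(\Gamma)$ and $\rL(\Lambda)$ are von Neumann equivalent in the sense of \cite{IPR19}.
\end{itemize}
\end{lettercor}

We derive Theorem \ref{thm-main} from a noncommutative version of the property called tautness in \cite{BFS13}.

\begin{letterthm}\label{thm-taut}
Let $\Gamma<G$ be a uniform lattice and $\sM$ a coupling of $\Gamma$ with itself. There is a unique $\sM$-valued spectral measure $E$ on $G$ such that $(\gamma,k)\cdot E(U)=E(\gamma Uk^{-1})$ for all $\gamma,k\in\Gamma$ and all Borel sets $U\subset G$.
\end{letterthm}

The proof of Theorem \ref{thm-taut} has three parts. First, we transport through the coupling uniformly bounded representations that approach the trivial one, and deduce that the two length functions agree on a definite portion of $\sM$. This needs decay faster than $e^{-R}$ for vectors concentrated on small projections. Kostant's spectral gap for $\mathrm{PSp}(n,1)$ yields exactly $e^{-R}$, and Lemma \ref{lem-decay} improves this to $e^{-3R/2}$ by passing to the tensor square. Second, we construct a normal stationary state and use the argument of Houdayer's noncommutative Nevo--Sageev theorem \cite{Ho24,NS11} to show that boundary maps are multiplicative. Third, we lift these maps to the space of horospheres and prove that their values commute. Spectral measures on the boundary, their heights, and commutation in a shared tensor leg also appear in \cite{OAI26}; we use no result of that paper.

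\section{Proofs of the main results}

\subsection{Notation and quoted results}

Until the proof of Theorem \ref{thm-main}, $\Gamma<G$ is a uniform lattice and $D$ is a relatively compact Borel fundamental domain for $G/\Gamma$. Normalize the curvature of $X$ to lie in $[-4,-1]$. Fix $o\in X$, with stabilizer $K$ and tangent space $\mathfrak p$, and put $|g|=d(o,go)$. Balls of radius $R\geq1$ in $G$ and in $\Gamma$ have size $\asymp e^{QR}$, where $Q=4n+2$ or $Q=22$. So $Q$ is even and $Q\geq10$. We write $\lambda_\Gamma$ for the regular representation.

Let $B=\partial X$, $\overline X=X\cup B$, and let $\nu$ be the $K$-invariant probability measure on $B$. Functions on $\overline X$ are restricted to $\Gamma$ through $\gamma\mapsto\gamma o$. For $b\in B$ put $\hat b(x)=\exp\lim_{z\to b}(d(x,z)-d(o,z))$, so that $\frac{\rd g\nu}{\rd\nu}(b)=\hat b(go)^{-Q}$. The space of horospheres is the cone of functions
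$$\Xi=\{a\hat b\mid a>0,\ b\in B\}.$$
The action $g\xi=\xi\circ g^{-1}$ preserves the measure $a^{Q-1}\rd a\,\rd\nu(b)$ and the continuous pairing $[\xi,\eta]=\inf_{x}\xi(x)\eta(x)$. We put $|\xi|=\xi(o)$. The visual metric on $B$ is $\varrho(b,b')=[\hat b,\hat b']^{1/2}$.

For $0<s<Q/2$, the spherical function $\varphi_s(g)=\int\hat b(go)^{-s}\rd\nu(b)$ is $\asymp e^{-s|g|}$. The heat kernel $h_t$ is radially decreasing and $\int h_t\varphi_s=e^{-s(Q-s)t}$. The Green function $\int_0^\infty e^{s(Q-s)t}h_t\,\rd t$ is locally integrable and is $\asymp e^{-(Q-s)|g|}$ for $|g|\geq1$, locally uniformly in $s$. We also use the following facts.

\begin{itemize}
\item[(F1)] By Kostant's theorem \cite{Ko69}, a radial function $c\geq0$ acts with norm at most $\int c\varphi_2$ in every unitary representation of $G$ without invariant vectors. Inducing, we get: if $u$ is a unitary representation of $\Gamma$ without invariant vectors and $\langle u_\gamma\xi,\eta\rangle\geq0$ for all $\gamma$, then $\sum_{|\gamma|\leq R}\langle u_\gamma\xi,\eta\rangle\lesssim e^{(Q-2)R}\|\xi\|\|\eta\|$. Also $\|\sum_{|\gamma|\leq R}\lambda_\Gamma(\gamma)\|\lesssim Re^{QR/2}$.
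\item[(F2)] There are finitely supported Herz--Schur multipliers $m_i$ on $\Gamma$, of uniformly bounded norm, with $m_i\to1$ pointwise \cite{CH89}.
\item[(F3)] There are continuous maps $\mu_i:B\to\operatorname{Prob}(\Gamma)$, each supported on a finite set, such that $\|k\mu_i(b)-\mu_i(kb)\|_1\to0$ for $k\in\Gamma$ and $\mu_i(b)\to\delta_b$ on $\overline X$, both uniformly in $b$. (Average along geodesic rays.)
\item[(F4)] Every $\Gamma$-equivariant measurable map from $B$ or $B\times B$ to a separable unitary representation is essentially constant \cite{BM02}.
\item[(F5)] $(B,\nu)$ is the Poisson boundary of a generating measure on $\Gamma$, and the inclusion is the only $\Gamma$-equivariant unital completely positive (ucp) map $\rC(B)\to\rL^\infty(B)$ \cite[Chapter VI]{Ma91}.
\item[(F6)] The only probability measure on $G$ invariant under conjugation by $\Gamma$ is $\delta_e$ \cite[Section 2]{BFS13}.
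\item[(F7)] Every embedding $B\to B$ that preserves the cross-ratios of $\varrho$ is given by an element of $G$ \cite{Bo96}.
\end{itemize}

Suppose that a group acts on $(\sM,\Tr)$ with fundamental domain $p$. Then $x\mapsto\Tr(pxp)$ is a trace on the fixed point algebra and does not depend on $p$. The map $x\mapsto xp$ identifies the corresponding $\rL^2$-space with $\rL^2(\sM)p$, and $\rL^2(\sM)$ is a multiple of the regular representation. We write $p_k$ for the translates of $p$, and $j(h)=\sum_kh(k)p_k$ for bounded $h$.

For a self-coupling we call the two copies $\Gamma_1,\Gamma_2$, their actions $\alpha,\sigma$, and their fundamental domains $q,p$, with $\Tr(p)=1$. We put $\sN=\sM^{\Gamma_2}$, with its $\alpha$-invariant tracial state $\tau$. The coupling is {\em ergodic} if $\sM^{\Gamma_1\times\Gamma_2}=\C1$. For existence statements we may assume that $\sM$ has separable predual, by passing to the algebra generated by all translates of the fundamental domains.

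\subsection{Reduction to ergodic couplings}

\begin{lem}\label{lem-domains}
Let $p,p'$ be fundamental domains of finite trace for an action of $\Gamma$, with associated maps $j,j'$. Put $c_k=\sum_lp_lp'_{lk}$ and $y_i=1-\sum_km_i(k)c_k$. These elements are $\Gamma$-invariant, $\sup_i\|y_i\|<\infty$, $\|y_i\|_2\to0$, and for $h\in\ell^\infty(\Gamma)$,
$$j(h)-j'(h)=j(h)y_i-y_ij'(h)+\sum_km_i(k)\,j\big(h-h(\,\cdot\,k)\big)c_k.$$
\end{lem}

\begin{proof}
We have $y_i=\sum_{l,l'}(1-m_i(l^{-1}l'))p_lp'_{l'}$, whose norm is at most the Herz--Schur norm of $1-m_i$. Also $\|y_i\|_2^2=\sum_k|1-m_i(k)|^2\Tr(pp'_k)\to0$. The identity follows from $c_kj'(h)=j(h(\,\cdot\,k))c_k$.
\end{proof}

Note that $h-h(\,\cdot\,k)\in c_0(\Gamma)$ when $h\in\rC(\overline X)$.

\begin{lem}\label{lem-unique}
A self-coupling has at most one equivariant spectral measure $E$ on $G$. In particular, $E$ commutes with $\sM^{\Gamma_1\times\Gamma_2}$.
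\end{lem}

\begin{proof}
Given $E$ and $E'$, the formula $U\times U'\mapsto\Tr(E(U)E'(U'))$ defines a $(\Gamma\times\Gamma)$-invariant measure on $G\times G$. It is finite on $D\times G$, which is a fundamental domain for $\Gamma_2$. The image of this finite measure under $(g,g')\mapsto g'g^{-1}$ is invariant under conjugation by $\Gamma$. By (F6), $E(U)E'(G\setminus U)=0$ for all $U$, so $E=E'$. For the last assertion, conjugate $E$ by invariant unitaries.
\end{proof}

The first half of the next proof is a proper proximality argument in the style of \cite{BIP21}.

\begin{lem}\label{lem-ergodic}
It suffices to prove Theorem \ref{thm-taut} for ergodic couplings.
\end{lem}

\begin{proof}
Put $\sZ=\sM^{\Gamma_1\times\Gamma_2}$ and $\sM_0=\sZ'\cap\sM$. We first show that $\Tr$ is semifinite on $\sM_0$. Let $1-e$ be the supremum of the projections of finite trace in $\sM_0$. Then $e$ lies in the centre of $\sZ$. If $f\leq e$ is a projection of finite trace, the element of least $2$-norm in the closed convex hull of $\{u^*fu\mid u\in\mathscr U(\sZ)\}$ is $0$, so $\inf_u\Tr(u^*fuf)=0$. Letting $f$ increase to $e$, we find $u_n\in\mathscr U(\sZ)$ with $eu_n^*pu_ne\to0$ weakly.

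Let $\Psi$ be a pointwise weak cluster point of the maps $x\mapsto eu_n^*xu_ne$. It is completely positive and equivariant, it vanishes on $j(c_0(\Gamma))$, and $\tau\circ\Psi\leq\tau$ on $\sN$. Lemma \ref{lem-domains} with $p'=\alpha_\gamma(p)$ and the Cauchy--Schwarz inequality give $\Psi(j(h))=\alpha_\gamma\Psi(j(h))$ for $h\in\rC(\overline X)$. So $\Psi\circ j$ maps $\rC(\overline X)$ into $\sM^{\Gamma_1}$. Composing with the trace of that algebra gives a finite $\Gamma$-invariant measure on $\overline X$. Such a measure is zero, hence $e=0$.

Let $\sR=\overline\bigotimes_{\Gamma\times\Gamma}\mathrm M_2(\C)$ with the Bernoulli action, and put $\sM_1=\sM_0\ovt\sR$. We claim that $\sM_1$ is a coupling. Let $x$ be the trace preserving conditional expectation of $p$ onto $\sM_0$, so that $\sum_k\sigma_k(x)=1$. Then $P=\sum_kx^{1/2}u_kx^{1/2}$ is a projection of finite trace in $\sM_1\rtimes\Gamma_2$. As $\sR$ is diffuse, there is a projection $f\in\sM_1$ whose expectation onto $\sM_0$ is $x$. The action is properly outer, so the centre of the crossed product lies in $\sM_0$. Thus $P$ and $f$ have the same trace against central elements, and $P=v^*v$, $f=vv^*$ for some $v=\sum_kv_ku_k$.

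From $v=vP$ we get $v_k=y\sigma_k(x^{1/2})$, where $y=\sum_lv_l\sigma_l(x^{1/2})$. Now $vv^*=f$ reads $y\sigma_k(y^*)=\delta_{k,e}f$. So $y^*y$ is a projection of finite trace with orthogonal translates. Their sum $z$ satisfies $x^{1/2}zx^{1/2}=x$ because $v^*v=P$. As $z$ is invariant, $z=1$. The same argument applies to $\Gamma_1$, which proves the claim.

Expand an invariant element of $\sM_1$ in an orthonormal basis of $\rL^2(\sR)$ that is permuted by $\Gamma\times\Gamma$, with finite stabilizers apart from the vector $1$. If $a$ is the coefficient of a basis vector other than $1$, then $a'=\sum_k\sigma_k(a^*a)$ lies in $\sN$ and $\sum_\gamma\alpha_\gamma(a')$ is bounded. So $\tau(a')=0$ and $a=0$. The invariant elements of $\sM_1$ therefore form the centre of $\sZ$, which is central in $\sM_1$. Hence $\sM_1$ is a direct integral of ergodic couplings. Their spectral measures are unique, so they depend measurably on the fibre and integrate to a spectral measure $E$ for $\sM_1$. The two copies of $E$ in $\sM_0\ovt\sR\ovt\sR$ agree by Lemma \ref{lem-unique}. Thus $E$ takes its values in $\sM_0\subset\sM$.
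\end{proof}

\subsection{Uniformly bounded representations}

Call a uniformly bounded representation $\pi$ of $\Gamma$ on a separable Hilbert space $H$ {\em essentially tempered} if, for finite rank projections $P_N\uparrow1$,
$$\lim_N\Big\|\sum_ka_k\otimes\pi(k)(1-P_N)\Big\|\lesssim\Big\|\sum_ka_k\otimes\lambda_\Gamma(k)\Big\|$$
for all finitely supported families of operators $(a_k)$. Call a sequence $(\pi_j)$ on $H$ {\em admissible} if it has a common bound and converges pointwise in norm to an essentially tempered representation. Conjugates of admissible sequences are admissible. So are tensor products, since $\lambda_\Gamma\otimes\pi$ is similar to $\lambda_\Gamma\otimes1$.

The following representations go back to Cowling. See \cite{ACD04} for the compact picture, \cite{Do04} for a bound independent of $s$, and \cite{Ni20} for $s=0$. We include a proof of the form we need.

\begin{lem}\label{lem-ub}
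There are a Hilbert space $H=\C\one\oplus H'$, an orthonormal basis $\mathcal B\ni\one$, and representations $\pi_s$ of $G$ on $H$, for $0\leq s\leq1$, such that:
\begin{itemize}
\item[$(\rm i)$] $\sup_{s,g}\|\pi_s(g)\|<\infty$.
\item[$(\rm ii)$] $\pi_0=1\oplus\pi'$, and $\|\pi_s(g)-\pi_0(g)\|\to0$ as $s\to0$.
\item[$(\rm iii)$] $\pi_0$, $\pi'$ and $\pi_1$ are essentially tempered on $\Gamma$.
\item[$(\rm iv)$] $\langle\pi_s(g)\one,\one\rangle=\varphi_s(g)$. Each coefficient with respect to $\mathcal B$ is $O(e^{-s|g|})$ for $\pi_s$ and $O(e^{-|g|})$ for $\pi'$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\nabla$ be the horizontal gradient on $B$, $L=\nabla^*\nabla$, and $\|f\|_r=\|(1+L)^{r/2}f\|_{\rL^2}$. For integer $r$ this norm is equivalent to the one given by horizontal derivatives of order at most $r$, and the other orders are obtained by interpolation \cite{Fo75,RS76}. Put $r=Q/2-s$, $f^0=f-\int f\rd\nu$, and
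$$(\pi_s(g)f)(b)=\hat b(go)^{-s}f(g^{-1}b),\qquad\|f\|_{(s)}^2=\Big|\int f\rd\nu\Big|^2+s^{-1}\|f^0\|_r^2.$$
For $s>0$ we identify this space with $H=\rL^2(B)$ by $f\mapsto\int f\rd\nu+s^{-1/2}(1+L)^{r/2}f^0$. Let $\mathcal B$ consist of eigenfunctions of $L$.

The operator $(1+L)^{r/2}\pi_s(g)(1+L)^{-r/2}$ is locally bounded and holomorphic in $s\in\C$. Its block from constants to functions of mean zero vanishes at $s=0$. After the rescaling by $s^{-1/2}$, both off-diagonal blocks are $O(s^{1/2})$. This gives (ii), where $\pi'$ is the translation action on functions modulo constants and $\pi_0$ now denotes the limit. It also gives (i) for $g$ in a compact set.

For (i) it remains to bound the powers of a unit translation $a$ along a geodesic through $o$, with endpoints $b_\pm$. Choose $\chi\in\rC_c^\infty(B\setminus\{b_\pm\})$ equal to $1$ on an open set $U$ that meets $aU$ and whose translates cover $B\setminus\{b_\pm\}$. Let $m(f)$ be the mean of $f$ on $U$, and $\osc(f)=\|\chi(f-m(f))\|_r$. Then, uniformly for $0\leq s\leq1$,
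\begin{equation}\label{eq-annuli}
\|f^0\|_r^2\asymp\sum_{j\in\mathbb Z}e^{-2s|j|}\osc(f\circ a^j)^2.
\end{equation}
Indeed, for $s=0,1$ the order $r$ is an integer. The bound for the sum then follows from scaling and Hardy's inequality at $b_\pm$, applied to $\nabla f$ in order $r-1<Q/2$. The reverse bound follows by reassembling $\nabla f$ with an $a$-equivariant partition of unity and applying $L^{-1}\nabla^*$. Both the decomposition and the reassembly are linear maps, so both bounds interpolate.

Put $N(f)^2=\sum_j(\osc(F_j)^2+s^2|m(F_j)|^2)$, where $F_j=\pi_s(a^{-j})f$. This quantity is $\pi_s(a)$-invariant. On $\supp\chi$ we have $F_j=e^{-s|j|}(1+O(s))f\circ a^j$, with $O(s)$ uniform in $\rC^\infty$. So, up to constants, $F_j$ may be replaced by $e^{-s|j|}f\circ a^j$. The means $m_j=m(f\circ a^j)$ satisfy $|m_{j+1}-m_j|\lesssim\osc(f\circ a^j)+\osc(f\circ a^{j+1})$. Young's inequality and \eqref{eq-annuli} give $s^2\sum_je^{-2s|j|}|m_j-m_0|^2\lesssim\|f^0\|_r^2$. Hence $N(f)^2\asymp\|f^0\|_r^2+s|m_0|^2\asymp s\|f\|_{(s)}^2$, which proves (i).

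For (iii), we may work in the Sobolev space of integer order $r$, as this changes each operator by one of finite rank. By (F3), there are finitely many smooth real functions $f_l$ with $\sum_lf_l^2=1$ such that $u_k=\sum_lf_{kl}\cdot(f_l\circ k^{-1})$ is uniformly close to $1$ for $k$ in a given finite set. Put $Vf=(f_lf)_l$ and $V'((g_l)_l)=\sum_lf_lg_l$. Then $V'(\lambda_\Gamma(k)\otimes\pi_s(k))V=u_k\pi_s(k)$. By the Leibniz rule and compactness of lower order terms, the essential norms of $V$ and $V'$ are $O(1)$, and that of $1-u_k$ is $O(\|1-u_k\|_\infty)$. This proves (iii).

A coefficient of $\pi_s$ is the integral of $\pi_s(g)f$ against a smooth function, so it is $O(\varphi_s)$. For $\pi'$ this smooth function has mean zero. If $b_-$ is the endpoint of the ray from $o$ through $g^{-1}o$, the coefficient is therefore $O(\int\varrho(g^{-1}b,b_-)\rd\nu(b))=O(e^{-|g|})$.
\end{proof}

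From now until the end of the proof of Theorem \ref{thm-taut}, $\sM$ is an ergodic self-coupling. We transport representations from $\Gamma_2$ to $\Gamma_1$, as is done for unitary ones in \cite{IPR19}. For a uniformly bounded $\pi$, put
$$W=\sum_kp_k\otimes\pi(k),\qquad c(\gamma)=W^{-1}\alpha_\gamma(W),\qquad\ell(x)=W^{-1}(x\otimes1)W\quad(x\in\sN).$$
Both $c(\gamma)$ and $\ell(x)$ lie in $\sN\ovt\rB(H)$. On the space of columns $\sH(\pi)=\rL^2(\sN)\otimes H$, the formula $S(\gamma)\xi=c(\gamma)\alpha_\gamma(\xi)$ defines a uniformly bounded representation, and
$$S(\gamma)(\ell(x)\xi y)=\ell(\alpha_\gamma x)\,(S(\gamma)\xi)\,\alpha_\gamma(y)\qquad(x,y\in\sN).$$
For $\pi=\lambda_\Gamma$ this is the representation of $\Gamma_1$ on $\rL^2(\sM)$.

For $y\in\rL^2(\sM)p$ and $f\in H$, define $v(y,f)\in\sH(\pi)$ by $Wv(y,f)p=y\otimes f$. Thus $v(p,f)=1\otimes f$. We have $p(1\otimes f')^*S(\gamma)v(y,f)=\sum_k\langle\pi(k)f,f'\rangle\,p\,\alpha_\gamma\sigma_k(y)$, and the terms have orthogonal right supports. So, for contractions $x,x'\in\sN$,
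\begin{equation}\label{eq-coef}
|\langle S(\gamma)(v(y,f)x),x'\otimes f'\rangle|^2\leq\sum_k|\langle\pi(k)f,f'\rangle|^2\,\|p\,\alpha_\gamma\sigma_k(y)\|_2^2.
\end{equation}

We also need a two-sided version. Let $\tilde\pi$ be a second representation, on $\tilde H$. Let $\Gamma_1$ act on $\sH(\pi,\tilde\pi)=\rL^2(\sN\ovt\rB(\tilde H,H))$ by $\theta\mapsto c(\gamma)\alpha_\gamma(\theta)\tilde c(\gamma)^*$. The formula $\theta^\sharp p=\sum_kp_k\theta p\,\tilde\pi(k^{-1})^*$ defines a bounded invertible map onto $\sH(\pi\otimes\overline{\tilde\pi})$. On the dense subspace where this sum is finite and $\theta$ is an algebraic tensor, it is characterized by $W_{\pi\otimes\overline{\tilde\pi}}\,\theta^\sharp=W\theta\tilde W^*$. Hence it is $\Gamma_1$-equivariant. Moreover
\begin{equation}\label{eq-sharp}
(\theta\tilde\ell(x)^*)^\sharp=\theta^\sharp x^*,\qquad\langle\theta^\sharp,x\otimes f\otimes\overline{f'}\rangle=\langle\theta,(1\otimes ff'^*)\tilde\ell(x)\rangle.
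\end{equation}

Fix a free ultrafilter $\omega$. An admissible sequence gives a representation $S^\omega$ on the Hilbert space ultrapower $\sH^\omega$ of $\sH=\rL^2(\sN)\otimes H$. Let $\sL=\rL^2(\sN^\omega)\otimes H$ be the closed span of the vectors $(x_j\otimes f)_j$ with $\sup_j\|x_j\|<\infty$.

\begin{lem}\label{lem-decay}
For every admissible sequence, $\sL$ and $\sL^\perp$ are $S^\omega$-invariant, and $S^\omega|_\sL$ depends only on the limit representation. For $\xi\in\sL^\perp$, $\eta\in\sH^\omega$ and $R\geq1$, we have, with $\kappa=3/2$,
\begin{equation}\label{eq-decay}
\sum_{|\gamma|\leq R}|\langle S^\omega(\gamma)\xi,\eta\rangle|\lesssim e^{(Q-\kappa)R}\|\xi\|\|\eta\|.
\end{equation}
\end{lem}

\begin{proof}
The operators $c_j(\gamma)$ converge $*$-strongly, which gives the first assertions.

Let $I\subset\ell^\infty(\sN)$ be the ideal of sequences with $\lim_\omega\|x_j\|_2=0$. It acts on $\sH^\omega$ on the right, and on the left through $(\ell_j)$. The left action is similar to a $*$-representation. An approximate unit of $I$ thus yields two commuting bounded idempotents, and they commute with $S^\omega$. Call the vectors in their ranges {\em right singular} and {\em left singular}. Both ranges lie in $\sL^\perp$; for the left one, use $\|\ell_j(x)^*(1\otimes f)\|\lesssim\|x\|_2\|f\|$. So it suffices to consider right singular vectors, left singular vectors, and vectors of $\sL^\perp$ killed by $I$ on both sides.

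{\em Vectors killed by $I$.} We adapt the reasoning of \cite{Oz04}. For such a $\xi\in\sL^\perp$, the vector $(1\otimes P_N)\xi$ lies in both $\sL$ and $\sL^\perp$, so it is $0$. Apply Lemma \ref{lem-domains} with $p'=\alpha_\gamma(p)$, and write $c_k(\gamma)$, $y_i(\gamma)$ for the resulting elements. Then
$$\ell_j(1-y_i(\gamma))S_j(\gamma)=\sum_km_i(k)\,c_k(\gamma)\alpha_\gamma\otimes\pi_j(k).$$
Since $I$ kills $S^\omega(\gamma)\xi$ on the left, a diagonal argument shows that $\ell(y_i(\gamma))S^\omega(\gamma)\xi\to0$ as $i\to\infty$. Let $|z_\gamma|\leq1$. Essential temperedness, (F2) and (F1) give
$$\Big\|\sum_{|\gamma|\leq R}z_\gamma S^\omega(\gamma)\xi\Big\|\lesssim\sup_i\Big\|(\id\otimes m_i)\Big(\sum_{|\gamma|\leq R}z_\gamma S_{\lambda_\Gamma}(\gamma)\Big)\Big\|\,\|\xi\|\lesssim Re^{QR/2}\|\xi\|.$$
This implies \eqref{eq-decay} with $\kappa=2$.

{\em Singular vectors.} For columns $\xi=u|\xi|$ and $\eta=v|\eta|$, we have
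$$\langle\xi,\eta\rangle=\tau\big(|\eta|^{1/2}v^*u|\xi|^{1/2}\cdot|\xi|^{1/2}|\eta|^{1/2}\big).$$
The Cauchy--Schwarz inequality gives $|\langle\xi,\eta\rangle|^2\leq\langle|\xi|,|\eta|\rangle\langle|\xi^*|,|\eta^*|\rangle$. If $c$ is invertible, operator monotonicity of the square root gives $|c\xi|\leq\|c\|\,|\xi|$ and $|(c\xi)^*|\leq\|c^{-1}\|\,c|\xi^*|c^*$. Therefore
\begin{equation}\label{eq-moduli}
|\langle S(\gamma)\xi,\eta\rangle|^2\lesssim\langle\alpha_\gamma|\xi|,|\eta|\rangle\cdot\langle c(\gamma)\alpha_\gamma(|\xi^*|)c(\gamma)^*,|\eta^*|\rangle,
\end{equation}
and the same holds in the ultrapower.

Let $\xi,\eta$ be unit vectors with $\xi$ right singular. We may represent $\xi$ so that the traces of the supports of $|\xi_j|$ tend to $0$. Then $|\xi_j|$ and $|\xi_j^*|$ tend to $0$ in $\rL^1$. In particular $|\xi|\in(\rL^2(\sN)\ominus\C1)^\omega$, and this space has no invariant vectors, by ergodicity and property (T). By (F1), the first factor in \eqref{eq-moduli} has sum $\lesssim e^{(Q-2)R}$ over the ball. The second factor is bounded. The Cauchy--Schwarz inequality gives \eqref{eq-decay} with $\kappa=1$.

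By \eqref{eq-sharp}, the antilinear equivariant isomorphism $\xi\mapsto(\xi^*)^\sharp$, from $\sH(\pi)$ through $\sH(1,\pi)$ to $\sH(\overline\pi)$, takes left singular vectors to right singular ones. So \eqref{eq-decay} holds with $\kappa=1$ on all of $\sL^\perp$, for every admissible sequence.

Now apply this conclusion to the admissible sequence $(\pi_j\otimes\overline{\pi_j})$. Let $\xi$ be right singular again. Since $|\xi_j^*|\to0$ in $\rL^1$, the second formula in \eqref{eq-sharp} shows that $|\xi^*|^\sharp$ is orthogonal to the space $\sL$ of the tensor square. Hence the second factor in \eqref{eq-moduli} has sum $\lesssim e^{(Q-1)R}$. The Cauchy--Schwarz inequality now gives $\kappa=3/2$. Left singular vectors follow as before.
\end{proof}

Induce $S$ to a uniformly bounded representation of $G$ on $\sV=\rL^2(D)\otimes\sH$, still denoted by $S$. A function $c$ on $G$ acts as $S(c)=\sum_\gamma c_\gamma\otimes S(\gamma)$, where $c_\gamma$ has kernel $c(x\gamma y^{-1})$ on $D\times D$. If $c$ is bounded, each $c_\gamma$ is compact. The next lemma is an inequality of Lasota--Yorke type. Time runs over $(0,\infty)$, or over the positive integers with counting measure.

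\begin{lem}\label{lem-LY}
Let $\pi$ be essentially tempered and let $(A_t)$ be a locally bounded semigroup on $\rL^2(D)^d\otimes\sH$, strongly continuous for $t>0$. Assume that some $A_{t_0}$ equals $\sum_\gamma c_\gamma\otimes S(\gamma)$, with $c_\gamma$ compact and $\sum\|c_\gamma\|<\infty$, and that $\sum_\gamma c_\gamma\otimes S^\omega(\gamma)$ has norm less than $1/2$ on $\rL^2(D)^d\otimes\sL^\perp$. Let $\mathcal T,\mathcal T'$ be countable sets that each generate $\sH$ as a right $\sN$-module. Assume that for all bounded $h,h'$ and all $v\in\mathcal T$, $v'\in\mathcal T'$, the function
$$\beta(t)=\sup_{\|x\|,\|x'\|\leq1}|\langle A_t(h\otimes vx),h'\otimes v'x'\rangle|$$
satisfies $\varepsilon\int e^{-\varepsilon t}\beta(t)\rd t\to0$ as $\varepsilon\to0$. Then $\|A_t\|$ decays exponentially.
\end{lem}

\begin{proof}
Enumerate as $(w_i)$ the vectors $h\otimes v$, with $v\in\mathcal T$ and $h$ in a basis of bounded functions. Put $\mathcal K_N=\{\sum_{i\leq N}w_ix_i\mid\|x_i\|\leq N\}$. The ultrapowers of these sets have dense union in $\rL^2(D)^d\otimes\sL$. By compactness of the $c_\gamma$, the ultrapower of $A_{t_0}$ is supported on $\rL^2(D)^d\otimes\sH^\omega$ on both sides. So it maps every unit vector to within less than $1/2$ of $\rL^2(D)^d\otimes\sL$.

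It follows that, for some $N$, $A_{t_0}$ maps the unit ball into the $1/2$-neighbourhood of $\mathcal K_N$. Otherwise a sequence of counterexamples would contradict the previous sentence. The same holds for $A_{t_0}^*$ and a set $\mathcal K'_N$ built from $\mathcal T'$. Put $n(t)=\|A_t\|$ and $n'(t)=\sup_{\mathcal K_N}\|A_tw\|$. Let $\beta_N(t)$ be the supremum of $|\langle A_tw,w'\rangle|$ over $\mathcal K_N\times\mathcal K_N'$. Then
$$n(t+t_0)\leq\tfrac12n(t)+n'(t),\qquad n'(t+t_0)\leq\tfrac12n'(t)+\beta_N(t).$$
Integrating over bounded intervals gives $\int e^{-\varepsilon t}n\lesssim1+\int e^{-\varepsilon t}\beta_N=o(1/\varepsilon)$. Thus $\|A_t\|<1$ for some $t$.
\end{proof}

\subsection{A normal stationary state}

Put
$$Z(a,b)=\sum_{\gamma,k}\Tr(q_\gamma p_k)\,e^{-a|\gamma|-b|k|}.$$

\begin{prop}\label{prop-lengths}
We have $\limsup_{\delta\to0^+}\delta\,Z\big(\frac{Q+\delta}2,\frac{Q+\delta}2\big)>0$.
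\end{prop}

\begin{proof}
Suppose not. Since $Z$ is log-convex and $Z(Q+\delta,0)\lesssim1/\delta$, we get $\delta Z(Q-2+\delta,2)\to0$. Put $u(\gamma)^2=\sum_k\Tr(q_\gamma p_k)e^{-2|k|}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-small}
\delta\sum_\gamma e^{-(Q-1+\delta)|\gamma|}u(\gamma)\longrightarrow0.
\end{equation}

{\em Step 1: an exponential gain.} Take $\pi=\pi_1$ and $A_t=e^{(Q-1)t}S(h_t)$. Writing $h_t$ as a mixture of indicator functions of balls, Lemma \ref{lem-decay} bounds the norm of $A_t$ on $\rL^2(D)\otimes\sL^\perp$ by a multiple of $e^{(Q-1)t}\int h_t\varphi_{3/2}$. This tends to $0$. Let $\mathcal T'=1\otimes\mathcal B$. Let $\mathcal T$ consist of the vectors $v(\sum_{\gamma'\in F}q_{\gamma'}p,f)$, with $F$ finite and $f\in\mathcal B$. By \eqref{eq-coef}, the corresponding coefficients of $S(\gamma)$ are $\lesssim\sum_{\gamma'\in F}u(\gamma\gamma')$. Define $\delta\asymp\varepsilon$ by $(1-\delta)(Q-1+\delta)=Q-1-\varepsilon$. The Green function estimate and \eqref{eq-small} verify the last hypothesis of Lemma \ref{lem-LY}. So $\|A_t\|$ decays exponentially.

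Put $m(\gamma,k)=\Tr(p\,\alpha_\gamma(p_k))$ and $Z'(a,b)=\sum m(\gamma,k)e^{-a|\gamma|-b|k|}$. We have
$$\langle S(\gamma)(1\otimes\one),1\otimes\one\rangle=\sum_km(\gamma,k)\varphi_1(k).$$
For small $\varepsilon>0$, integrate the corresponding coefficient of $e^{\varepsilon t}A_t$ over $t$. The lower bound for the Green function shows that $Z'(a,1)<\infty$ for some $a<Q-1$. Also $Z'(b,b)<\infty$ for every $b>Q/2$. This follows from (F1), because $\sum_ke^{-b|k|}p_k$ lies in $\rL^2(\sM)$, a multiple of the regular representation of $\Gamma_1$. Since $1<2<Q/2$, log-convexity gives $Z'(Q-2-4\varepsilon,2)<\infty$ for some small $\varepsilon>0$. Put $z=1+\varepsilon$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-gain}
\sum_\gamma e^{-(Q-z)|\gamma|}\Big(\sum_km(\gamma,k)e^{-2|k|}\Big)^{1/2}<\infty.
\end{equation}

{\em Step 2: an operator on gradients.} Let $R$ be large and let $a_R$ be the normalized indicator function of the ball of radius $R$ in $G$. Choose a smooth radial probability density $a$, supported in $R-1\leq|g|\leq R$, with derivative $O(e^{-QR})$. Put $A=S(a)$. For a $K$-fixed vector $\xi$ of class $\rC^1$, let $\rd\xi\in\mathfrak p^*\otimes\sV$ be the differential at $o$ of the map $go\mapsto S(g)\xi$. We claim that
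\begin{equation}\label{eq-T}
\rd(A\xi)=T\,\rd\xi,\qquad T=S(c),\qquad\|c(g)\|\leq Ce^Ra_R(g),
\end{equation}
where $c:G\to\operatorname{End}(\mathfrak p^*)$ does not depend on the representation and $C$ does not depend on $R$.

Indeed, in polar coordinates $(t,\theta)\in\R_+\times B$, the vector $\rd(A\xi)(Y)$ is the integral of the orbit map of $\xi$ against $-a'(t)\langle Y,\theta\rangle$. The function $\langle Y,\cdot\rangle$ has mean zero, so it equals $Lu_Y$ for a smooth $u_Y$. Integrate by parts on $B$. The exponential map stretches horizontal vectors by $\sinh t$, which proves \eqref{eq-T}.

Take $\pi=\pi'$. By Lemma \ref{lem-decay}, $T$ has norm $O(e^{-R/2})$ on the part corresponding to $\sL^\perp$. A ball of radius $R$ around $go$ contains a proportion $O_R(e^{-Q|g|})$ of any sphere centred at $o$. Hence
$$a_R^{*N}(g)\lesssim_Re^{-(Q-z)|g|}\int a_R^{*(N-1)}\varphi_z=e^{-(Q-z)|g|}\Big(\int a_R\varphi_z\Big)^{N-1}.$$
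As $\int a_R\varphi_z\asymp e^{-zR}$ and $z>1$, for large $R$ the kernel of $T^N$ is $\lesssim_R2^{-N}e^{-(Q-z)|g|}$. By \eqref{eq-coef} and \eqref{eq-gain}, Lemma \ref{lem-LY} applies with $\mathcal T=\mathcal T'=1\otimes(\mathcal B\setminus\{\one\})$. So $T$ has spectral radius less than $1$ for $\pi'$.

{\em Step 3: the deformation.} Consider the admissible sequence $(\pi_{1/j})$. Fix $R$ so large that Step 2 applies and that $T^\omega$ has norm less than $1$ on the part corresponding to $\sL^\perp$ for this sequence. Let $\mathscr E_j$ be the closure of the space of gradients $\rd\xi$ for $\pi_{1/j}$. It is $T_j$-invariant. We claim that $T^\omega$ has spectral radius less than $1$ on $\prod_\omega\mathscr E_j$.

Otherwise, since approximate eigenvectors in an ultraproduct give true ones, there is $\eta=(\rd\xi_j)_j\neq0$ with $T^\omega\eta=\mu\eta$ and $|\mu|\geq1$. By compactness of the operators $c_\gamma$, the vector $\eta$ takes values in $\rL^2(D)\otimes\sH^\omega$. We have the invariant decomposition
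$$\sH^\omega=\rL^2(\sN^\omega)\oplus(\rL^2(\sN^\omega)\otimes H')\oplus\sL^\perp.$$
The last two components of $\eta$ vanish, by Step 2 and the choice of $R$. So $\eta$ takes values in the unitary representation $\mathscr U=\rL^2(D)\otimes\rL^2(\sN^\omega)$ of $G$.

The cocycle $b(g)=(S_j(g)\xi_j-\xi_j)_j$ vanishes on $K$, and $b(\exp Y)=\int_0^1\exp(tY)\,\eta(Y)\rd t$ for $Y\in\mathfrak p$. It is therefore a continuous cocycle with values in $\mathscr U$. By property (T), $b(g)=g\xi-\xi$ for some $\xi$ orthogonal to the invariant vectors. Then $\eta=\rd\xi$, and \eqref{eq-T} gives $A\xi=\mu\xi$. By (F1), $\xi=0$. This proves the claim.

Hence there is $N$ such that $\|T_j^N|_{\mathscr E_j}\|\leq1/2$ for $\omega$-almost all $j$. Let $w\in\sV$ be the constant function $1\otimes\one$, and put $\xi_j=A_jw$. Since $\pi_0$ fixes $\one$, we have $\xi_j\to w$ and $\rd\xi_j\to0$. Also $\|A_j\xi-\xi\|\lesssim_R\|\rd\xi\|$. So, for $\omega$-almost all $j$, the sequence $(A_j^i\xi_j)_i$ converges to a nonzero $G$-invariant vector. Thus $\sH(\pi_{1/j})$ has a nonzero $\Gamma$-invariant vector.

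However, $\sum_km(\gamma,k)=1$, and $m(\gamma,k)\to0$ as $\gamma\to\infty$ for each $k$. By \eqref{eq-coef} and Lemma \ref{lem-ub}(iv), all coefficients of $\sH(\pi_{1/j})$ vanish at infinity. This is a contradiction.
\end{proof}

Let $\sA=(\rL^\infty(B)\ovt\sM)^{\Gamma_2}\supset\sN$, with the action $\alpha$ of $\Gamma_1$. By (F4), applied to $\rL^2(\sM^{\Gamma_1})$, we have $\sA^{\Gamma_1}=\C1$. The next proof combines Patterson's construction with the multiplicative domain argument in the proof of \cite[Theorem A]{Ho24}.

\begin{lem}\label{lem-boundary}
There is a faithful normal $\Gamma_1$-equivariant ucp map $\Theta:\sA\to\rL^\infty(B)$, and $\Theta|_\sN=\tau$. There is a $\Gamma_1$-equivariant ucp map $\Phi:\rC(B)\to\sA$. Every such $\Phi$ extends to a normal $*$-homomorphism from $\rL^\infty(B)$ to the multiplicative domain of $\Theta$, with $\Theta\circ\Phi=\id$.
\end{lem}

\begin{proof}
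For $x\in\sA$ put $P(x)=\int x(b)\rd\nu(b)\in\sM$. Let $\delta\to0$ along a sequence realizing the limit superior in Proposition \ref{prop-lengths}. Define a measure on $\overline X$ by
$$\nu_x=\lim_\omega\delta\sum_\gamma e^{-(Q+\delta)|\gamma|}\Tr(q_\gamma P(x))\,\delta_{\gamma o}.$$
Comparison of the sum with an integral over $G$ gives $|\nu_x|\lesssim\|x\|\nu$. Moreover $\nu_{\alpha_\gamma x}=\frac{\rd\nu}{\rd\gamma\nu}\gamma\nu_x$. So $\Theta_0(x)=\rd\nu_x/\rd\nu$ is positive and equivariant.

Suppose that $\Theta_0$ is singular. Then there are projections $e\in\sA$ with $\nu_e=0$ and $\Tr(pP(1-e))$ arbitrarily small. Put $s=(Q+\delta)/2$, $y_1=\sum e^{-s|\gamma|}q_\gamma$ and $y_2=\sum e^{-s|k|}p_k$. Then $\delta\|y_i\|_2^2\lesssim1$. Inserting $1=P(e)+P(1-e)$ in $Z(s,s)=\Tr(y_1y_2)$ gives
$$\delta Z(s,s)\lesssim\big(\delta\Tr(y_1^2P(e))\big)^{1/2}+\big(\delta\Tr(y_2^2P(1-e))\big)^{1/2}.$$
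The first term tends to $\nu_e(B)^{1/2}=0$. The second is $\lesssim\Tr(pP(1-e))^{1/2}$, because $e$ is $\Gamma_2$-equivariant and $\delta\sum_ke^{-(Q+\delta)|k|}k^{-1}\nu\lesssim\nu$. This contradicts Proposition \ref{prop-lengths}.

The normal part $\Theta$ of $\Theta_0$ is therefore nonzero, and it is equivariant. Its support projection and $\Theta(1)$ are invariant, hence scalar. After normalization, $\Theta$ is faithful and ucp. The density of $\nu\circ\Theta|_\sN$ is stationary for the measure in (F5). By strict concavity of $x\mapsto\tau(x^{1/2})$ it is invariant, hence equal to $1$. Taking Poisson transforms gives $\Theta|_\sN=\tau$.

By (F3), a pointwise weak cluster point of the maps $x\mapsto\sum_k\mu_i(\cdot)(k)\sigma_k(x)$ is a $\Gamma_1$-equivariant ucp map $\sM\to\sA$. Precomposing with $f\mapsto\sum_\gamma f(\gamma b_0)q_\gamma$, for some $b_0\in B$, gives a map $\Phi$. For any such map, $\Theta\circ\Phi=\id$ by (F5). The Schwarz inequality gives
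$$|f|^2\leq\Theta(\Phi(f)^*\Phi(f))\leq\Theta(\Phi(|f|^2))=|f|^2.$$
As $\Theta$ is faithful, $\Phi$ is a $*$-homomorphism into the multiplicative domain of $\Theta$. It carries $\nu$ to the faithful normal state $\nu\circ\Theta$, so it extends normally.
\end{proof}

\subsection{Horospheres}

Let $\sC=(\rL^\infty(\Xi)\ovt\sM)^{\Gamma_2}\supset\sA$, with the trace $\Tr_\sC(x)=\int\Tr(px(\eta)p)\rd\eta$. For a bounded Borel function $F$ on $\R_+$ and $f\in\rC_c(\Xi)$, put
$$(F*f)(\xi)=\int F([\xi,\xi'])f(\xi')\rd\xi'.$$
The following lemma is a noncommutative form of Sullivan's measurable rigidity argument \cite{Su82}.

\begin{lem}\label{lem-horo}
The map $\Phi$ extends to a normal $*$-homomorphism $\rL^\infty(\Xi)\to\sC$ that commutes with $\Gamma_1$ and with dilations. It is given by $\sM$-valued spectral measures $\Phi_\eta$ on $\Xi$, for $\eta\in\Xi$, and can be chosen so that:
\begin{itemize}
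\item[$(\rm a)$] For almost every $(\eta,\eta')$ and all compact $U,U'\subset\Xi$, we have $\Phi_\eta(U)\Phi_{\eta'}(U')=0$ unless $[\eta,\eta']\in[U,U']$.
\item[$(\rm b)$] There is $C>0$ such that $\int F([\eta,\eta'])\Phi_{\eta'}(f)\rd\eta'=C\,\Phi_\eta(F*f)$ almost everywhere, for all $F$ and $f$ as above.
\end{itemize}
\end{lem}

\begin{proof}
{\em The extension.} Let $\theta_t(x)(\eta)=x(e^t\eta)$. Then $\int\theta_t\,\rd t$ is a faithful normal semifinite operator valued weight from $\sC$ to $\sA$. Put $\psi=\nu\circ\Theta$ and write $\psi\circ\int\theta_t\,\rd t=\Tr_\sC(h\,\cdot)$. Then $\theta_t(h)=e^{-Qt}h$, the unitaries $h^{it}$ implement the modular group of $\psi$, and $\Tr_\sC(x1_{(1,\infty)}(h))=\psi(x)/Q$ for $x\in\sA$.

The algebra $\Phi(\rL^\infty(B))$ lies in the centralizer of $\psi$, so it commutes with $h$. Also $\alpha_\gamma(h)=\Phi(\frac{\rd\gamma\nu}{\rd\nu})h$. We extend $\Phi$ equivariantly by sending $|\xi|^{-Q}$ to $h$. For $x\in\sN$ and $f\in\rL^\infty(B)$ we have $\psi(x\Phi(f))=\tau(x)\nu(f)$. Hence the extension is normal on $\rL^\infty(\Xi)$, and
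\begin{equation}\label{eq-volume}
\int\Phi_\eta(f)\rd\eta=\Big(\int f(\xi)\rd\xi\Big)1\qquad(f\geq0).
\end{equation}

{\em A unitary.} By \eqref{eq-volume}, the formula $V(f\otimes\zeta)(\eta)=\Phi_\eta(f)\zeta$ defines an isometry $V\in\rB(\rL^2(\Xi))\ovt\sM$ of $\rL^2(\Xi)\otimes\rL^2(\sM)$. It commutes with dilations, and $V(f\otimes1)=\Phi(f)V$. So, for $g\in\rC(B)$, the operator $V^*(g\otimes1)V$ commutes with $\rL^\infty(\Xi)$ and with dilations. We obtain a $\Gamma_2$-equivariant ucp map $\rC(B)\to(\rL^\infty(B)\ovt\sM)^{\Gamma_1}$. By Lemma \ref{lem-boundary} with the two groups exchanged, it is multiplicative.

Hence $VV^*$ commutes with $\rL^\infty(B)$ and with dilations. These generate a maximal abelian subalgebra $\rL^\infty(B\times\widehat\R)$ of $\rB(\rL^2(\Xi))$, on which $\Gamma$ acts through $B$ alone. By equivariance and (F4),
$$VV^*\in(\rL^\infty(B\times\widehat\R)\ovt\sM^{\Gamma_1})^{\Gamma_2}=\rL^\infty(\widehat\R).$$
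So $VV^*$ commutes with $V$, and $V$ is unitary.

{\em The pairing.} Let $\sC_2=(\rL^\infty(\Xi^2)\ovt\sM)^{\Gamma_2}$, so that $\rL^2(\sC_2)=\rL^2(\Xi^2)\otimes\rL^2(\sM)p$. Unitarity of $V$ says that $f\otimes x\mapsto\Phi(f)x$ is a unitary from $\rL^2(\Xi)\otimes\rL^2(\sN)$ onto $\rL^2(\sC)$. Taking adjoints, so is $x\otimes f'\mapsto x\Phi(f')$. Composing the latter with $V$ in the other variable gives a unitary
$$J:\rL^2(\Xi^2)\otimes\rL^2(\sN)\to\rL^2(\sC_2),\qquad J(f\otimes f'\otimes x)(\eta,\eta')=\Phi_\eta(f)\,x\,\Phi_{\eta'}(f').$$
The function $[\eta,\eta']^{it}$ is central in $\sC_2$. Its conjugate by $J$ thus commutes with $\rL^\infty(\Xi^2)$, and is given by a $\Gamma_1$-equivariant field of unitaries $Y_t(\xi,\xi')$ on $\rL^2(\sN)$. By homogeneity, $[\xi,\xi']^{-it}Y_t(\xi,\xi')1$ is a function on $B\times B$. By (F4) and ergodicity, it is a constant multiple of $1$, necessarily of the form $c^{it}1$ with $c>0$.

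Compose $\Phi$ with a dilation so that $c=1$. This multiplies the right side of \eqref{eq-volume} by a constant $C$, and then $C^{-1}J$ is unitary. We get
\begin{equation}\label{eq-pairing}
F([\eta,\eta'])\,J(u\otimes1)=J\big(F([\xi,\xi'])u\otimes1\big)\qquad(u\in\rL^2(\Xi^2)).
\end{equation}
Applying this to countably many indicator functions gives (a). For (b), take $g\in\rC_c(\Xi)$ and $x\in\sN$, and pair both sides with $\Phi(g)x$. Let $U=\supp g$ and $U'=\supp f$. The left side gives
$$\big\langle F([\eta,\eta'])J(1_U\otimes f\otimes1),J(g\otimes1_{U'}\otimes x)\big\rangle=C^2\,\overline{\tau(x)}\int\overline g\,(F*f),$$
by \eqref{eq-pairing}. The right side gives the same value, by \eqref{eq-volume}. The elements $\Phi(g)x$ are total in $\rL^2(\sC)$, so (b) follows.
\end{proof}

\begin{lem}\label{lem-commute}
For almost every $(\eta_1,\eta)$, the spectral measure $\Phi_\eta$ commutes with $\Phi_{\eta_1}(\rC(B))$.
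\end{lem}

\begin{proof}
Fix $\eta_1$ such that (a) holds for almost every $\eta$. Let $N$ be the horospherical group fixing $\eta_1$, and choose $\eta_0$ with $[\eta_1,\eta_0]=1$. Almost every point of $\Xi$ is uniquely of the form $an\eta_0$, with $a>0$ and $n\in N$. In these coordinates the measure is $a^{Q-1}\rd a\,\rd n$, and
$$[\eta_1,an\eta_0]=a,\qquad[an\eta_0,a'n'\eta_0]=aa'\|n^{-1}n'\|^2.$$
Here $\|n\|=[\eta_0,n\eta_0]^{1/2}$ is a gauge that is homogeneous for the dilations $\delta_t$ of $N$.

Let $U,U'\subset\Xi$ be compact sets with disjoint images in $B$. Take $\zeta,\zeta'$ in the ranges of $\Phi_{\eta_1}(U)$ and $\Phi_{\eta_1}(U')$, and put $k_u(n,a)=\langle\Phi_{an\eta_0}(u)\zeta,\zeta'\rangle$. By (a), this number depends only on the restriction of $u$ to
$$\Xi_a=\{\xi\mid a\in[U,\xi]\cap[U',\xi]\}.$$
Every point of $B$ is at a definite distance from the image of $U$ or from that of $U'$. Hence $|\xi|\asymp a$ on $\Xi_a$.

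Let $f\in\rC_c(\Xi)$. Then $k_f$ is integrable by \eqref{eq-volume}, and it vanishes for $a$ outside a compact subset of $(0,\infty)$. Let $\rd m$ be the polar measure on the unit sphere of $N$, and put
$$w_t(n)=\iint k_f\big(n\,\delta_{t/\sqrt{a'}}(m),a'\big)\,a'^{\,Q/2-1}\rd a'\,\rd m.$$
The map $t\mapsto w_t$ is continuous from $(0,\infty)$ to $\rL^1(N)$. For $F\in\rC_c(0,\infty)$, (b) reads
\begin{equation}\label{eq-spheres}
C\,k_{F*f}(n,a)=\int_0^\infty F(at^2)\,w_t(n)\,t^{Q-1}\rd t.
\end{equation}
If $F$ is supported far enough from $0$, then $F*f$ vanishes on $\bigcup_{1\leq a\leq2}\Xi_a$. So the left side is $0$ for $1\leq a\leq2$, and therefore $w_t=0$ for all large $t$.

Let $v\in\rC_0(N)$ be an analytic vector for right translation. Then $t\mapsto\int w_tv$ is real analytic on $(0,\infty)$, since $a'$ and $m$ range over compact sets. It therefore vanishes identically. Analytic vectors are dense, so $w_t=0$ for all $t$. By \eqref{eq-spheres}, $k_{F*f}=0$ for all $F\in\rC_c(0,\infty)$.

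Letting $U,U',\zeta,\zeta'$ vary in countable families, we find that $\Phi_\eta(F*f)$ commutes with $\Phi_{\eta_1}(\rC(B))$ for almost every $\eta$. Countably many functions $F*f$ separate the points of $\Xi$, so they generate its Borel $\sigma$-algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-taut}]
By Lemmas \ref{lem-unique} and \ref{lem-ergodic}, it remains to construct $E$ for an ergodic coupling. By Lemma \ref{lem-commute}, the slices of $\Phi(\rC(B))$ generate an abelian algebra $\rL^\infty(\Omega)\subset\sM$ that commutes with almost every $\Phi_\eta$. Disintegrate over $\Omega$. For almost every $x\in\Omega$ we get a measurable map $T_x:B\to B$. In the fibre over $x$, the spectral measure $\Phi_{\hat b}$ is carried by the ray above $T_xb$. So it is the spectral measure of a positive nonsingular operator $\Delta_x(b)$.

By Lemma \ref{lem-horo}(a), for almost all $b,b'$ we have $T_xb\neq T_xb'$ and
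$$\Delta_x(b')=\frac{\varrho(b,b')^2}{\varrho(T_xb,T_xb')^2}\,\Delta_x(b)^{-1}.$$
Applying this to three points shows that $\Delta_x(b)$ is a scalar. Fix two generic points $b_1,b_2$. Both $\varrho(b,b_1)+\varrho(b,b_2)$ and $\varrho(T_xb,T_xb_1)+\varrho(T_xb,T_xb_2)$ are bounded above and below, so the same is true of $\Delta_x$. Thus $T_x$ agrees almost everywhere with a bi-Lipschitz embedding that preserves cross-ratios. By (F7), it is given by an element $g_x\in G$.

Let $E$ be the spectral measure of the map $x\mapsto g_x$. Then $\Phi_{\hat b}(f)=\int f(gb)\rd E(g)$ for $f\in\rC(B)$. This formula determines $E$, so the equivariance of $\Phi$ gives that of $E$.
\end{proof}

\subsection{Couplings with an arbitrary group}

We need one unique continuation statement.

\begin{lem}\label{lem-continuation}
Let $\mu$ be a finite complex measure on $G$ and $O\subset B$ a nonempty open set. Suppose that the image of $\mu$ under $g\mapsto g\eta$ is zero for every $\eta\in\Xi$ above $O$. Then the same holds for every $\eta\in\Xi$.
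\end{lem}

\begin{proof}
Let $f\in\rC_c(\Xi)$ and $k(\eta)=\int f(g\eta)\rd\mu(g)$. This function is continuous and integrable, and it vanishes above $O$. For bounded $F$, the function $(F*k)(\eta)=\int(F*f)(g\eta)\rd\mu(g)$ also vanishes above $O$. Take $\eta_1$ above $O$, and use the coordinates from the proof of Lemma \ref{lem-commute}. For $t\in\R$, the function $k_t(n)=\int k(an\eta_0)a^{it+Q-1}\rd a$ is integrable and compactly supported on $N$. For $g$ near the identity,
$$\int[g\eta_1,n\eta_0]^{it}\,k_t(n)\,\rd n=0.$$

Differentiate at $g=e$ along an ordered monomial $Y_1\cdots Y_m$ in a graded basis of the opposite horospherical algebra. The kernel becomes a smooth homogeneous function on $N$, hence a polynomial, whose degree is the weight of the monomial. It is also a polynomial in $t$, with leading term $(it)^m\prod_i l_{Y_i}$, where $l_Y(n)$ is the derivative of $\log[g\eta_1,n\eta_0]$ along $Y$. Up to a nonzero constant, $l_Y(n)$ is the Killing form of $Y$ and $\operatorname{Ad}(n)H_0$, where $H_0$ generates the dilations. So the $l_Y$ are exponential coordinates on $N$.

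In each degree, these derivatives therefore form a basis of the homogeneous polynomials, except for finitely many $t$. Thus $k_t=0$ for all but countably many $t$, and $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
A group that maps onto a lattice of $G$ with finite kernel is measure equivalent to $\Gamma$. For the converse we may assume that $\Gamma$ is uniform, because $G$ has uniform lattices and von Neumann equivalence is transitive \cite{IPR19}. Let $\sM$, $p$, $r$ be as in the statement. Then $(\sM\ovt\sM)^\Lambda$ is a self-coupling of $\Gamma$, and $p'=\sum_\lambda\lambda(p)\otimes\lambda(r)$ is a fundamental domain for $\Gamma_1$. Let $E$ be given by Theorem \ref{thm-taut}. We use leg notation in $\sM^{\ovt3}$ and first prove that
\begin{equation}\label{eq-legs}
E_{13}\text{ commutes with }E_{23}.
\end{equation}

Define elements of $\rL^\infty(B)\ovt\sM\ovt\sM$ by
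$$\Phi(f)(b)=\int f(gb)\rd E(g),\qquad\Delta^{it}(b)=\int|g\hat b|^{it}\rd E(g).$$
Let $\sigma$ be the action of $\Gamma$ on the last leg. Define a ucp map $\Psi$ from $\ell^\infty(\Gamma)\ovt\sM^{\ovt3}$ to $\rL^\infty(B)\ovt\sM^{\ovt3}$ as the weak limit
$$\Psi(x)=\lim_{i\to\omega}\sum_k\mu_i(\cdot)(k)\,\sigma_k(x(k)).$$
We use the same letter for the two-leg version. Let $j,j'$ be associated with the $\Gamma_1$-fundamental domains $E(D^{-1})$ and $p'$. By (F3), $\Psi(j(f))=\Phi(f)$ for $f\in\rC(\overline X)$. Also $(\nu\otimes\id)\circ\Psi$ preserves the trace of the $\Gamma_1$-fixed algebra of the self-coupling. As in the proof of Lemma \ref{lem-ergodic}, Lemma \ref{lem-domains} gives $\Psi(j'(f))=\Phi(f)$. So $j'(\rC(\overline X))$ lies in the multiplicative domain of $\Psi$.

Put $e_t(k)=e^{it|k|}$ and $x_t=\Psi(\overline{e_t}\otimes j'(e_t))$. By the form of $p'$, the algebras $j'(\ell^\infty(\Gamma))_{13}$ and $j'(\ell^\infty(\Gamma))_{23}$ commute. Hence $(x_t)_{23}$ commutes with $\Phi(f)_{13}$.

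The function $e_t(\gamma^{-1}\cdot)\overline{e_t}$ extends continuously to $\overline X$, with boundary values $f_\gamma(b)=\hat b(\gamma o)^{it}$. Together with (F3), this gives
$$\alpha_\gamma(x_t)=\Phi(f_\gamma)x_t,\qquad x_t(kb)=|k\hat b|^{-it}\sigma_k(x_t(b)).$$
The unitary $\Delta^{it}$ satisfies the same relations. By (F4), the contraction $c_t=\Delta^{-it}x_t$ is a constant, and it is an invariant element of the self-coupling. Lemma \ref{lem-unique}, applied to the self-couplings $(\sM\ovt\sM)^\Lambda$ and $(\sM\ovt\sM^\Gamma\ovt\sM)^\Lambda$, shows that $(c_t)_{23}$ commutes with $E_{23}$ and $E_{13}$.

Since $D$ is bounded, $\|\Psi(\overline{e_t}\otimes j(e_t))-\Delta^{it}\|=O(t)$. Since $\|e_t-e_t(\,\cdot\,k)\|_\infty\leq|t||k|$, Lemma \ref{lem-domains} shows that $x_t-\Psi(\overline{e_t}\otimes j(e_t))\to0$ weakly as $t\to0$. So $c_t\to1$ weakly, and the range projection $z_t$ of $c_t$ tends to $1$ strongly. Now $[\Delta^{it}_{23},\Phi(f)_{13}](z_t)_{23}=0$, and the same holds with $\Delta^{it}$ replaced by any of its powers. Taking $t=s/m$ and $m\to\infty$, we conclude that $\Delta_{23}^{is}$ commutes with $\Phi(f)_{13}$ for all $s$. The elements $\Phi(f')_{23}=\Psi(j'(f')_{23})$ also commute with $\Phi(f)_{13}$. By continuity in $b$, for every $b\in B$ the image of $E_{23}$ under $g\mapsto g\hat b$ commutes with the image of $E_{13}$ under $g\mapsto gb$.

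Let $g_1\neq g_2$ in $G$. Choose compact neighbourhoods $U_i$ of $g_i$ and a nonempty open set $O$ such that $U_1b\cap U_2b=\emptyset$ for $b\in O$. For $\zeta_i$ in the range of $E_{13}(U_i)$, Lemma \ref{lem-continuation} applies to $\mu=\langle E_{23}(\cdot)\zeta_1,\zeta_2\rangle$. Thus $E_{13}(U_2)\Phi(f)(b)_{23}E_{13}(U_1)=0$ for all $b$ and $f$. As $g_1,g_2$ are arbitrary, each $\Phi(f)(b)_{23}$ commutes with $E_{13}$. These operators generate the range of $E_{23}$, which proves \eqref{eq-legs}.

The rest follows Furman's argument \cite{Fu99}, in the form given in \cite{BFS13}. By \eqref{eq-legs}, the second leg slices of $E$ generate an abelian $(\Gamma\times\Lambda)$-invariant algebra $\sD=\rL^\infty(\Omega)\subset\sM$. By Lemma \ref{lem-unique}, the flip sends $E(U)$ to $E(U^{-1})$. So $E$ takes values in $\sD\ovt\sD$. It is given by a map $F:\Omega^2\to G$ with
$$F(\gamma x,\gamma'y)=\gamma F(x,y)\gamma'^{-1},\quad F(\lambda x,\lambda y)=F(x,y),\quad F(y,x)=F(x,y)^{-1}.$$
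The spectral projections of $F(x,y)F(y,z)F(z,x)$ lie in $(\sM\ovt\sM^\Gamma\ovt\sM^\Gamma)^\Lambda$. This algebra has a faithful normal finite trace that is invariant under the first copy of $\Gamma$. By (F6), the product equals $e$ almost everywhere.

Put $h=F(\cdot,z)$ for a generic $z$. Then $F(x,y)=h(x)h(y)^{-1}$ and $h(\gamma x)=\gamma h(x)$. The element $\rho(\lambda)=h(\lambda x)^{-1}h(x)$ does not depend on $x$, and $\rho$ is a homomorphism. The spectral measure $E_0$ of $h$ has the required equivariance.

The measure $m=\Tr\circ E_0$ is left $\Gamma$-invariant, and $m(D^{-1})=\Tr(p)$. So it is a Radon measure. If $\rho(\lambda_n)$ were bounded for distinct $\lambda_n$, the projections $\lambda_n(E_0(D^{-1}))$ would all lie under one projection of finite trace. This is impossible, since they tend weakly to $0$ in $\rL^2(\sM)$. Hence $\ker\rho$ is finite and $\rho(\Lambda)$ is discrete.

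If $D'$ is any Borel fundamental domain for $G/\rho(\Lambda)$, then $\sum_\lambda\lambda(E_0(D'))=|\ker\rho|\,1$. So $m(D')=|\ker\rho|\Tr(r)$. Finally, unfolding gives $\int_{G/\Gamma}g_*m\,\rd g=\Tr(p)\vol$. Evaluating at $D'$, we get
$$\Tr(p)\vol(G/\rho(\Lambda))=|\ker\rho|\Tr(r)\vol(G/\Gamma).$$
So $\rho(\Lambda)$ is a lattice, and the stated formula holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The implication (i) $\Rightarrow$ (ii) and the equivalence of (ii) and (iii) are proved in \cite{IPR19}. If (ii) holds, then by Theorem \ref{thm-main} the group $\Lambda$ maps onto a lattice of $G$ with finite kernel. This gives (i).
\end{proof}

\end{document}
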